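# The Gromov–Lawson–Stolz theorem for every surgery stable curvature cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a proper, open, convex, $O(n)$-invariant cone of curvature operators which contains the curvature of $S^2\times\mathbb R^{n-2}$. Hoelzel showed that such a condition is preserved by surgery in codimension at least three. We prove that a closed simply connected manifold of dimension $n\ge5$ has a metric with curvature in $C$ if and only if it is non-spin or its $\alpha$-invariant vanishes. Thus all these conditions, however narrow, are topologically equivalent to positive scalar curvature. For spin manifolds with arbitrary fundamental group $\pi$, existence depends only on the class in $ko_n(B\pi)$. Stolz's metrics on $\mathbb{HP}^2$-bundles do not satisfy the narrow conditions. We construct new metrics on $\mathbb{HP}^2$ with less symmetry, and show that up to spin bordism the structure group $PSp(3)$ reduces to $T^3\rtimes\mathbb Z/2$.

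**AMS Classification numbers.** Primary: 53C21. Secondary: 57R15, 57R90, 55N22.

**Keywords.** Positive scalar curvature, curvature cones, surgery, spin bordism, transfer, Baas–Sullivan singularities.

## 1 Introduction

**1.1 Motivation.** By Gromov–Lawson [GL] and Stolz [St1], a closed simply connected manifold of dimension at least five has a metric of positive scalar curvature (psc) exactly when it is non-spin or $\alpha(M)=0$. The existence proof has two ingredients: a surgery theorem [GL], [SY] and a supply of psc generators for bordism groups. Botvinnik [Bo] carried both over to manifolds with Baas–Sullivan singularities, changing the spaces and keeping the curvature condition. Here we keep the spaces and ask how far the condition can be strengthened.

Let $\mathcal A_n$ be the space of algebraic curvature operators on $\Lambda^2\mathbb R^n$, with inner product $\langle R,S\rangle=\operatorname{tr}RS$. For a plane $\sigma\subset\mathbb R^n$, let $R_\sigma$ be the orthogonal projection onto the line $\Lambda^2\sigma$. This is the curvature operator of $S^2\times\mathbb R^{n-2}$, and $\langle R,R_\sigma\rangle$ is the sectional curvature of $R$ on $\sigma$.

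A *surgery cone* is an open, convex, $O(n)$-invariant cone $C\subsetneq\mathcal A_n$ containing the operators $R_\sigma$. A *$C$-metric* is a metric whose curvature operator lies in $C$ in every orthonormal frame. Hoelzel [Ho] proved that surgery in codimension at least three preserves the existence of a $C$-metric. So the first ingredient is always available.

**Naive Question.** *Does the Gromov–Lawson–Stolz classification hold for every surgery cone?*

**Examples.** (1) The largest surgery cone is $\{\operatorname{tr}R>0\}$, the psc condition.

(2) For $\varepsilon>0$, the conditions $\sec>-\varepsilon\operatorname{scal}$ and $R>-\varepsilon\operatorname{scal}$ define surgery cones.

(3) Fix $0<\delta\le1$. Require $\langle R,S\rangle>0$ for every $S\in\mathcal A_n$ with sectional curvatures in $[\delta,1]$. This defines a surgery cone. It is the psc cone for $\delta=1$, and it shrinks as $\delta\to0$.

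(4) Let $\mathcal K_n$ be the closed convex cone generated by the $R_\sigma$. This is Petrunin's cone of nonnegative cosectional curvature, which arises in polyhedral approximation [P]. For $0<\varepsilon<1$ put
$$C_n(\varepsilon)=\{A-B:\ A,B\in\mathcal K_n,\ \operatorname{tr}B<\varepsilon\operatorname{tr}A\}.$$
An operator in $C_n(\varepsilon)$ is a signed combination of curvatures of two-spheres, whose negative weights total less than $\varepsilon$ times its positive weights. Every surgery cone contains some $C_n(\varepsilon)$; see Lemma 2.1.

**1.2 Earlier results.** Sung [Su] answered the question for the first cone in Example (2). Hoelzel [Ho, Theorem C] answered it for all cones containing every nonzero operator $R\ge0$. This hypothesis makes Stolz's generators usable, since they are bundles whose fibre is $\mathbb{HP}^2$ with its symmetric metric.

The hypothesis fails in Examples (3) and (4) when the parameter is small and $n\geq 8$. Indeed, the symmetric metric on $\mathbb{HP}^2$ itself violates these conditions (Lemma 2.2). One might therefore expect further obstructions. These do occur for conditions which are stable only under surgery of higher codimension: Bettiol and Goodman [BGo] give such conditions that force twisted $\widehat A$-genera to vanish.

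**1.3 Main geometric result.** In codimension three there is no further obstruction.

**Theorem 1.1.** *Let $C\subset\mathcal A_n$ be any surgery cone, and let $M$ be a closed simply connected manifold of dimension $n\ge5$. Then $M$ has a $C$-metric if and only if either $M$ is not spin, or $M$ is spin and $\alpha(M)=0$.*

The spin case is part of the following statement. For the psc cone it is due to Stolz and Jung; see [RS], [F].

**Theorem 1.2.** *Let $C\subset\mathcal A_n$ be a surgery cone, and let $M$ be a closed connected spin manifold of dimension $n\ge5$ with fundamental group $\pi$. Suppose that the class of $M$ in $ko_n(B\pi)$ is zero, or is represented by some closed spin manifold with a $C$-metric. Then $M$ has a $C$-metric.*

**Corollary 1.3.** *Let $n\ge5$, and suppose that the index map $ko_n(B\pi)\to KO_n(C_r^*\pi)$ is injective. Then a closed connected spin $n$-manifold with fundamental group $\pi$ has a psc metric if and only if it has a $C$-metric for every surgery cone $C$.*

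The corollary applies, for example, to free groups, free abelian groups and orientable surface groups [RS].

One cannot pass to $\varepsilon=0$ in Example (4). Operators in $\mathcal K_n$ are nonnegative, and in each dimension only finitely many closed simply connected manifolds have metrics with nonnegative curvature operator (see the introduction of [Ho]). We do not decide whether every psc manifold, with no condition on the fundamental group, satisfies every surgery cone.

**1.4 Key ideas and constructions of the proof.** The task is to find new bordism generators, and this takes two steps.

The first step is geometric. A certain circle acts semifreely on $\mathbb{HP}^2$ with fixed set $\mathbb{CP}^2$ and quotient $S^7$; see Arnold [A] and Atiyah–Berndt [AB]. In the quotient, the fixed set has codimension three. We form a Gromov–Lawson neck around it in the round $S^7$, lift the metric with very short circle fibres, and close the neck upstairs through Berger spheres. The result is a $C_8(\varepsilon)$-metric on $\mathbb{HP}^2$.

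This metric is invariant under a subgroup $K=T^3\rtimes\mathbb Z/2$ of $G=PSp(3)$, but not under $G$. The second step reduces the structure group to $K$. The Becker–Gottlieb transfer [BG] does not do this at the primes 2 and 3, because $\chi(G/K)=24$. We replace the tangent bundle of $G/K$ by another homogeneous bundle with the same $w_1$ and $w_2$, and with Euler number $\pm11$. It defines a second transfer in spin bordism, and the two transfers together give an integral reduction.

Stolz's splitting theorem then handles the prime 2. At odd primes we use manifolds with Baas–Sullivan singularities, following Jung and Führing [F].

Section 2 collects facts about cones and surgery. Sections 3 and 4 carry out the two steps. Section 5 treats manifolds with singularities, and Section 6 proves the theorems.

## 2 Surgery cones

**2.1 The cones $C_n(\varepsilon)$.** For $m\le n$ we regard $\mathcal A_m$ as a subspace of $\mathcal A_n$ by adding flat directions.

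**Lemma 2.1.**

(i) *$C_n(\varepsilon)$ is a surgery cone containing $\mathcal K_n\setminus\{0\}$, and $C_m(\varepsilon)\subset C_n(\varepsilon)$ for $m\le n$.*

(ii) *Every surgery cone $C$ satisfies $C_n(\varepsilon)\subset C\subset\{\operatorname{tr}R>0\}$ for some $\varepsilon>0$.*

*Proof.* In (i) only openness needs an argument. The $R_\sigma$ span $\mathcal A_n$, since sectional curvatures determine a curvature operator. Expanding in a basis chosen among them, we can write any small operator as $A'-B'$ with $A',B'\in\mathcal K_n$ of small trace. Openness follows.

For (ii), invariance gives an $\varepsilon\in(0,1)$ such that $C$ contains the $\varepsilon$-ball about every $R_\sigma$. Let $A=\sum a_iR_{\sigma_i}$ with $a_i>0$ and $\sum a_i=1$. If $B\in\mathcal K_n$ has trace less than $\varepsilon$, then $|B|<\varepsilon$. Hence
$$A-B=\sum a_i(R_{\sigma_i}-B)\in C.$$
This proves the first inclusion.

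The $O(n)$-average of any $R\in C$ lies in $C$. It is a multiple of the identity with the same trace as $R$. In particular the identity belongs to $C$. If some $R\in C$ had $\operatorname{tr}R\le0$, convexity would give $0\in C$, and hence $C=\mathcal A_n$. $\square$

We call a $C_n(\varepsilon)$-metric an *$\varepsilon$-metric*. A closed manifold is *admissible* if it has an $\varepsilon$-metric for every $\varepsilon\in(0,1)$. By Lemma 2.1, this means that it has a $C$-metric for every surgery cone $C$.

**Lemma 2.2.** *The curvature operator of the Fubini–Study metric on $\mathbb{CP}^k$ lies in $\mathcal K_{2k}$. That of the symmetric metric on $\mathbb{HP}^2\times\mathbb R^{n-8}$ does not lie in $C_n(\varepsilon)$ for small $\varepsilon$.*

*Proof.* Average $R_\sigma$ over all complex lines $\sigma\subset\mathbb C^k$. The result is a $U(k)$-invariant Kähler curvature operator of positive trace, so it is a positive multiple of the Fubini–Study operator.

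We have $\bigcap_\varepsilon C_n(\varepsilon)=\mathcal K_n\setminus\{0\}$. If $R=\sum a_iR_{\sigma_i}$ with all $a_i>0$, the image of $R$ contains each $\Lambda^2\sigma_i$, and hence a skew endomorphism of rank two. For $\mathbb{HP}^2$ the image is $\mathfrak{sp}(2)\oplus\mathfrak{sp}(1)$. An element of this algebra has rotation angles $a\pm c$ and $b\pm c$. If three of these vanish, so does the fourth. Thus rank two does not occur. $\square$

**2.2 Scaling of bundles.** The following standard limit is used several times. Let $p:E\to B$ be a smooth bundle with compact base and fibre, either of which may have boundary. Choose a horizontal distribution, a metric $g_B$ on $B$, and a metric $h$ along the fibres. Extend $h$ by zero on horizontal vectors. Let $k_\lambda$ be symmetric forms on $E$ which vanish on vertical vectors and converge smoothly to $p^*g_B$ as $\lambda\to\infty$. Put
$$g_\lambda=h+\lambda^2k_\lambda.$$

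**Lemma 2.3.** *As $\lambda\to\infty$, the curvature operator of $g_\lambda$ differs from that of the fibre by $o(1)$, uniformly on $E$. For a fixed two-form $\Omega$ on $E$, the tensors $\Omega$ and $\nabla\Omega$ differ by $o(1)$ from the restriction of $\Omega$ to the fibre and its covariant derivative there. All norms are taken with respect to $g_\lambda$.*

*Proof.* In a local trivialization with coordinates $(x,y)$, substitute $x=x_0+\xi/\lambda$. Then
$$g_\lambda=h_{ab}\,(dy^a+\lambda^{-1}\Gamma^a_i\,d\xi^i)(dy^b+\lambda^{-1}\Gamma^b_j\,d\xi^j)+(k_\lambda)_{ij}\,d\xi^id\xi^j,$$
with coefficients evaluated at $(x_0+\xi/\lambda,y)$. On $|\xi|\le1$ this converges smoothly, and uniformly in $x_0$, to the product of the fibre over $x_0$ with a flat metric. In the same coordinates $\Omega$ converges to its restriction to that fibre. $\square$

The proof is also uniform in an additional compact parameter. Taking $k_\lambda=p^*g_B$ gives two consequences.

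**Corollary 2.4.**

(i) *If a closed manifold $F$ has an $\varepsilon$-metric, so does every bundle with closed base, fibre $F$ and structure group acting by isometries.*

(ii) *If $h_u$, $0\le u\le1$, is a smooth path of $\varepsilon$-metrics on a closed manifold $N$, then $h_u+\lambda^2du^2$ is an $\varepsilon$-metric on $N\times[0,1]$ for large $\lambda$.*

In (ii) we always take the path constant near its ends, so that the metric is a product there.

Now let $\theta$ be a connection with curvature $\Omega$ on a principal circle bundle over $(Q,g)$. O'Neill's formulas [Be, Chapter 9], written in an adapted orthonormal frame, give
$$R(g+\ell^2\theta^2)=R(g)+\ell\,L_1(\nabla\Omega)+\ell^2L_2(\Omega). \tag{1}$$
Here $\ell>0$ is a constant, $L_1$ is a universal linear map, and $L_2$ is a universal quadratic map.

**2.3 Surgery and bordism.**

**Theorem 2.5** (Hoelzel [Ho, Theorem A]). *Let $C$ be a surgery cone. If a closed manifold has a $C$-metric, so does every manifold obtained from it by a surgery of codimension at least three.*

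**Corollary 2.6.** *Let $M$ be closed and connected, of dimension $n\ge5$. Then $M$ has a $C$-metric in either of the following cases:*

(i) *$M$ is spin, and is spin bordant over $B\pi_1(M)$ to a manifold with a $C$-metric;*

(ii) *$M$ is simply connected and non-spin, and is oriented bordant to a manifold with a $C$-metric.*

*Proof.* After adding a round sphere we may assume that the other manifold is nonempty. In both cases $M$ is then obtained from it by surgeries of codimension at least three [GL], [RS]. Apply Theorem 2.5. $\square$

## 3 Invariant metrics on $\mathbb{HP}^2$

Let $\mathbb{HP}^2$ be the space of right quaternionic lines in $\mathbb H^3$. Let $H\subset Sp(3)$ be the subgroup generated by $U(3)$ and the scalar matrix $j$.

**Theorem 3.1.** *For every $\varepsilon\in(0,1)$ there is an $H$-invariant $\varepsilon$-metric on $\mathbb{HP}^2$.*

**3.1 The circle quotient.** Write a unit vector of $\mathbb H^3$ as $v=a+bj$ with $a,b\in\mathbb C^3$, and let $X$ be the complex $3\times2$ matrix $(a\ b)$. The line $[v]$ determines $X$ up to the right action of $SU(2)$. Let $S^7$ be the unit sphere in the space of traceless Hermitian $3\times3$ matrices. Define
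$$\Phi:\mathbb{HP}^2\to S^7,\qquad \Phi[v]=\frac{XX^*-\frac13I}{|XX^*-\frac13I|}.$$
The map $\Phi$ is $H$-equivariant, where $U(3)$ acts on $S^7$ by conjugation and $j$ acts by complex conjugation.

The matrices $XX^*$ form the boundary of the convex body of positive semidefinite matrices of trace one. Radial projection identifies this boundary with $S^7$, and is a diffeomorphism on the part of rank two. The matrix $XX^*$ determines $X$ up to $U(2)$. Hence the fibres of $\Phi$ are the orbits of the circle $U(1)/\{\pm1\}$ of scalar matrices.

This circle fixes $\mathbb{CP}^2=\{\operatorname{rank}X=1\}$ and acts freely elsewhere. On the normal bundle $\nu$ of $\mathbb{CP}^2$, which has real rank four, it acts by the Hopf action. Away from $\mathbb{CP}^2$, the map $\Phi$ is therefore a principal circle bundle.

By the singular value decomposition, every $U(3)$-orbit in $\mathbb{HP}^2$ contains exactly one point
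$$[\cos\varphi:j\sin\varphi:0],\qquad 0\le\varphi\le\pi/4.$$
These points form a geodesic normal to $\mathbb{CP}^2$. The map $\Phi$ sends it monotonically onto the arc of diagonal matrices from $\operatorname{diag}(2,-1,-1)/\sqrt6$ to $\operatorname{diag}(1,1,-2)/\sqrt6$. Let $r\in[0,\pi/3]$ be arclength along this arc, regarded as an invariant function on $S^7$.

For $0<r<\pi/3$ the orbit in $S^7$ is the flag manifold $F=U(3)/U(1)^3$. Its tangent bundle is the sum of three root plane fields. The differences of the eigenvalues along the arc are $\sqrt2\sin(r+k\pi/3)$, $k=0,1,2$. So the round metric is $dr^2+g_r$, where
$$g_r=\sin^2r\;m_0+\sin^2(r+\tfrac\pi3)\,m_1+\sin^2(r+\tfrac{2\pi}3)\,m_2. \tag{2}$$
Here $m_0,m_1,m_2$ are fixed $H$-invariant forms supported on the three plane fields.

Project $F$ to $\mathbb{CP}^2$ by taking the top eigenline. The form $m_0$ is the unit round metric on the fibres $S^2$ of this projection. The form $g_0=\frac34(m_1+m_2)$ is pulled back from a metric on $\mathbb{CP}^2$.

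Put $\delta=\varepsilon/100$. Then
$$\mathbb{HP}^2=\Phi^{-1}\{r\ge\delta\}\cup_N D(\nu),\qquad N=S(\nu).$$
The restriction $\Phi:N\to F$ is the fibrewise Hopf map over $\mathbb{CP}^2$.

Let $\theta$ be the one-form on $N$ which is the Hopf form on each unit sphere $S^3$ and vanishes on the horizontal spaces of the normal connection. It is a $U(3)$-invariant connection on $N\to F$, and $j^*\theta=-\theta$.

These horizontal spaces project onto the sum of the plane fields of $m_1$ and $m_2$. Indeed, that sum is the only invariant complement to the fibres in $TF$, because the three root representations are inequivalent. Consequently
$$4\theta^2+m_0+\lambda^2g_0 \tag{3}$$
is the connection metric on $S(\nu)$ with round fibres of radius $2$ and base metric $\lambda^2g_0$.

**3.2 The neck.** The next lemma is the Gromov–Lawson bending construction [GL] in a case where the curvature can be written down exactly.

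**Lemma 3.2.** *For every sufficiently small $r_1>0$, the round metric on $\{r\ge\delta\}\subset S^7$ extends over an attached collar to an $H$-invariant $\varepsilon$-metric which equals $dt^2+g_{r_1}$ near the new boundary.*

*Proof.* On the collar we use $dt^2+g_{r(t)}$, with $0<r\le\delta$ and $0\le r'\le1$. Put $y=1-(r')^2$.

Let $e_0=\partial_t$, and let $e_1,\dots,e_6$ be an orthonormal basis adapted to the root planes. By (2), the principal curvatures of an orbit in the round sphere satisfy
$$\kappa_1=\kappa_2=\cot r\in\Big[\frac1{2r},\frac1r\Big],\qquad |\kappa_i|\le1\quad(3\le i\le6).$$
A slice of the collar has the same induced metric as this orbit, and its second fundamental form is multiplied by the constant $r'(t)$. By the Codazzi equation, the curvature components with exactly one index $0$ vanish, as they do in the round sphere.

The Gauss equation and the radial curvature equation now show that the curvature operator is diagonal in the basis $e_i\wedge e_j$. Its eigenvalues are
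$$K_{ij}=1+y\,\kappa_i\kappa_j,\qquad K_{0i}=1-y-r''\kappa_i\qquad(1\le i,j\le6,\ i\ne j).$$
Separating positive and negative eigenvalues writes the operator as $A-B$ with $A,B\in\mathcal K_7$, where
$$\operatorname{tr}A\ge K_{12}\ge1+\frac y{4r^2},\qquad \operatorname{tr}B\le\frac{14y}r+\frac{6|r''|}r.$$
Suppose that
$$r|r''|\le\delta\,(y+r^2). \tag{4}$$
Since $r\le\delta$, it follows that
$$\operatorname{tr}B\le20\delta\,(1+y/r^2)\le80\delta\operatorname{tr}A<\varepsilon\operatorname{tr}A.$$
So it suffices to find a function $r(t)$ satisfying (4) which is initially equal to $r_1$ and has $r'=1$ near $r=\delta$.

Choose a smooth $\psi:\mathbb R\to[0,1]$ which is $0$ for $t\le0$ and $1$ for $t\ge1$. Solve
$$\rho''=\frac{\delta\,\psi(t)}2\cdot\frac{1-(\rho')^2}{\rho},\qquad \rho=1\ \text{ for }t\le0.$$
The solution exists for all $t$, satisfies $0\le\rho'<1$, and tends to infinity. For $t\ge1$ we have $1-(\rho')^2=c\rho^{-\delta}$ with a constant $c>0$.

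The function $r(t)=r_1\rho(t/r_1)$ satisfies (4), and $y=c(r_1/r)^\delta$ once $r\ge r_1\rho(1)$. Take $r_1\rho(1)<\delta/2$. On $\delta/2\le r\le\delta$, multiply this expression for $y$ by a fixed cutoff function of $r$ which is $1$ near $\delta/2$ and $0$ near $\delta$. Continue the solution there by $r'=\sqrt{1-y}$.

On this interval $r''=-\frac12\,dy/dr=O(r_1^\delta)$. Hence (4) still holds when $r_1$ is small. $\square$

**3.3 Closing the neck.**

*Proof of Theorem 3.1.* Put $\lambda=1/\sin r_1$ and multiply the metric of Lemma 3.2 by $\lambda^2$. Its boundary metric becomes $m_0+\lambda^2k_\lambda$, where
$$k_\lambda=\sin^2(r_1+\tfrac\pi3)\,m_1+\sin^2(r_1+\tfrac{2\pi}3)\,m_2\longrightarrow g_0\quad\text{as }r_1\to0.$$

Fix also a metric $dt^2+f(t)^2g_{S^3}$ on $D^4$, with $f$ concave and nondecreasing, $f=\sin t$ near the centre, and $f=2$ near the boundary. Its curvature operator is diagonal, with eigenvalues $-f''/f\ge0$ and $(1-(f')^2)/f^2>0$. It therefore lies in $\mathcal K_4\setminus\{0\}$.

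We claim that for sufficiently small $r_1$ all of the following are $\varepsilon$-metrics:

(a) $m_0+\lambda^2\big((1-u)k_\lambda+ug_0\big)$ on $F$, for $0\le u\le1$;

(b) $\ell^2\theta^2+m_0+\lambda^2g_0$ on $N$, for $0<\ell\le2$;

(c) the connection metric on $D(\nu)$ with the chosen fibre metric and base metric $\lambda^2g_0$.

Statements (a) and (c) follow from Lemma 2.3.

For (b), apply Lemma 2.3 to $F\to\mathbb{CP}^2$ and the curvature form of $\theta$, and then use (1). Uniformly in $\ell\in(0,2]$, the curvature operator converges to that of the Berger sphere $(S^3,\ell^2\theta^2+m_0)$ times $\mathbb R^4$. This operator is diagonal, with nonzero eigenvalues
$$1-\frac{3\ell^2}{16},\qquad\frac{\ell^2}{16},\qquad\frac{\ell^2}{16}.$$
For $0\le\ell\le2$ these operators form a compact subset of $\mathcal K_7\setminus\{0\}$. This proves (b).

Fix such an $r_1$. To the manifold of Lemma 3.2 attach the cylinder which Corollary 2.4(ii) produces from the path (a). We obtain a compact manifold $Q$ with an $\varepsilon$-metric $g$. Near the boundary, $g$ is a product with cross-section $m_0+\lambda^2g_0$.

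Extend the circle bundle $\Phi$ over the attached collars as a product. By averaging, extend $\theta$ to a $U(3)$-invariant connection over $Q$ which satisfies $j^*\theta=-\theta$ and is a product near the boundary. By (1) and compactness, $g+\ell_0^2\theta^2$ is an $\varepsilon$-metric on the total space for some small $\ell_0\in(0,2)$.

Next attach the cylinder produced from the path (b) with $\ell_0\le\ell\le2$. Its far end carries the metric (3), so we can attach the disc bundle (c).

All pieces are $H$-invariant and are products near the gluing hypersurfaces. The resulting $H$-manifold is $\mathbb{HP}^2$ with a cylinder on $N$ inserted. It is equivariantly diffeomorphic to $\mathbb{HP}^2$. $\square$

## 4 Reduction of the structure group

Let $G=PSp(3)=Sp(3)/\{\pm1\}$, and let $T\subset G$ be the image of the diagonal torus of $U(3)$. The element $j$ has order two in $G$ and acts on $T$ by inversion. Put
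$$K=T\rtimes\langle j\rangle.$$
This group is contained in the image of $H$, so it preserves the metrics of Theorem 3.1.

**Theorem 4.1.** *For every space $X$, the map $\Omega^{Spin}_*(X\times BK)\to\Omega^{Spin}_*(X\times BG)$ is surjective.*

**4.1 A representation of $K$.** The character lattice of $T$ is
$$\Lambda=\{a_1x_1+a_2x_2+a_3x_3:\ a_i\in\mathbb Z,\ a_1+a_2+a_3\text{ even}\}.$$
The nine positive roots are $2x_i$ and $x_i\pm x_k$ for $i<k$.

For $\beta\in\Lambda$, let $L_\beta$ be the real representation of $K$ on $\mathbb C$ in which $T$ acts by $\beta$ and $j$ acts by conjugation. The element $j$ acts on each real root plane as a reflection. Hence $\mathfrak g/\mathfrak t$ is the sum of the $L_\beta$ over the positive roots. Define a second representation of dimension $18$ by
$$V=5L_{x_1-x_2}\oplus3L_{x_2-x_3}\oplus L_{x_1-x_3}.$$

**Lemma 4.2.** *The representations $V$ and $\mathfrak g/\mathfrak t$ have the same classes $w_1$ and $w_2$ in $H^*(BK;\mathbb Z/2)$. The associated bundles over $G/K$ have Euler numbers $\pm11$ and $24$, respectively.*

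The Euler numbers are taken with coefficients in the common orientation system.

*Proof.* The fibration $BT\to BK\to B\langle j\rangle$ has a section, and $H^1(BT;\mathbb Z/2)=0$. By its Serre spectral sequence, a class of degree at most two vanishes if its restrictions to $BT$ and $B\langle j\rangle$ vanish.

On $\langle j\rangle$ both representations are nine copies of the regular representation. On $T$ both are complex, so $w_1=0$, and $w_2\in\Lambda/2\Lambda$ is the sum of the weights. The two sums are
$$2(3x_1-x_2-2x_3)\qquad\text{and}\qquad 2(3x_1+2x_2+x_3).$$
Both lie in $2\Lambda$. This proves the first assertion.

Each Euler number is half of the corresponding number on the double cover $G/T$. For the tangent bundle the latter is $48$, the order of the Weyl group $W$. For $V$ it is the integral over $G/T$ of
$$e=(x_1-x_2)^5(x_2-x_3)^3(x_1-x_3).$$
Up to a sign depending on the orientation, this integral equals [BH]
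$$\frac{\sum_{w\in W}\operatorname{sgn}(w)\,w(e)}{8x_1x_2x_3\prod_{i<k}(x_i^2-x_k^2)}.$$

The group $W$ acts by signed permutations. So a monomial contributes only if its three exponents are odd and distinct. In degree nine they must be a permutation of $(5,3,1)$, and the monomial then contributes the sign of that permutation.

For odd $a,b,c$ with sum nine, the coefficient of $x_1^ax_2^bx_3^c$ in $e$ is
$$\binom5{a-1}\binom3c-\binom5a\binom3{c-1}.$$
It vanishes for $c=5$. The remaining values are as follows.

| $(a,b,c)$ | $(5,3,1)$ | $(5,1,3)$ | $(3,5,1)$ | $(1,5,3)$ |
|---|---|---|---|---|
| coefficient | $14$ | $2$ | $20$ | $-14$ |
| sign | $+$ | $-$ | $-$ | $+$ |

The signed sum is $14-2-20-14=-22$. $\square$

**4.2 Two transfers.**

*Proof of Theorem 4.1.* Let $B$ be a closed connected spin manifold with a map to $X$ and a principal $G$-bundle $P$. Let $J\subset\Omega^{Spin}_*(B)$ be the subgroup of classes represented by maps $h:B'\to B$ for which $h^*P$ reduces to $K$. It suffices to show that $J$ contains the fundamental class $[B]$.

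Let $U$ be either $V$ or $\mathfrak g/\mathfrak t$. Choose a section of $P\times_KU\to P/K$ transverse to the zero section, and let $Z_U$ be its zero set. Stably,
$$TZ_U=TB+P\times_K(\mathfrak g/\mathfrak t)-P\times_KU,$$
with all bundles pulled back to $Z_U$. By Lemma 4.2 the difference of the last two bundles has a spin structure on $P/K$. Thus $Z_U$ is a closed spin manifold of the same dimension as $B$.

The map $Z_U\to B$ is Poincaré dual to a class $u_U\in MSpin^0(B)$. Cap product with $u_U$ is given by transverse fibre product with $Z_U$. Such a fibre product maps to $P/K$, and so $P$ reduces to $K$ over it. Therefore
$$u_U\cap\Omega_*^{Spin}(B)\subset J. \tag{5}$$

The restriction of $u_U$ to a point is the signed number of zeros in a generic fibre $G/K$. With suitable orientations, Lemma 4.2 gives the values $11$ and $24$. Hence the class
$$u=11\,u_V-5\,u_{\mathfrak g/\mathfrak t}$$
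restricts to $121-120=1$.

Since $B$ is a finite connected complex, the kernel of $MSpin^0(B)\to MSpin^0(pt)$ is nilpotent. So $u$ is a unit. By (5),
$$[B]=u\cap\big(u^{-1}\cap[B]\big)\in J.\qquad\square$$

Let $\Omega_n^{adm}(X)\subset\Omega_n^{Spin}(X)$ be the subgroup of classes represented by admissible manifolds. Stolz's homomorphism
$$\Psi:\Omega^{Spin}_{n-8}(X\times BG)\to\Omega_n^{Spin}(X)$$
sends a principal $G$-bundle $P$ to the total space $P\times_G\mathbb{HP}^2$ [St1].

**Corollary 4.3.** *The image of $\Psi$ is contained in $\Omega_n^{adm}(X)$.*

*Proof.* By Theorem 4.1, each class in the image is represented by an $\mathbb{HP}^2$-bundle with structure group $K$. Its total space is admissible by Theorem 3.1 and Corollary 2.4(i). $\square$

## 5 Manifolds with singularities

We use the conventions of [Ba] and [Bo, Section 2]. Let $\Sigma=(P_1,\dots,P_k)$ be a list of closed spin manifolds. For $I\subset\{1,\dots,k\}$ write $P^I=\prod_{i\in I}P_i$.

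Suppose that a closed spin manifold $M\to X$ represents zero in the bordism group $\Omega^{Spin,\Sigma}_n(X)$ with singularities $\Sigma$. Then there is a compact spin manifold with corners $Y\to X$ such that
$$\partial Y=M\sqcup(\partial_1Y\cup\dots\cup\partial_kY),\qquad \bigcap_{i\in I}\partial_iY\cong\beta_IY\times P^I,$$
and these product structures are compatible with one another.

The psc version of the next theorem is due to Jung and Führing [F]. Convexity of the cone allows the same idea to work here.

**Theorem 5.1.** *If all the $P_i$ are admissible, the kernel of $\Omega_n^{Spin}(X)\to\Omega_n^{Spin,\Sigma}(X)$ is contained in $\Omega_n^{adm}(X)$.*

*Proof.* Take $Y$ as above. Choose compatible open collars $Y_i$ of the faces $\partial_iY$, disjoint from $M$, so that
$$Y_I=\bigcap_{i\in I}Y_i\cong\beta_IY\times P^I\times[0,3)^I.$$
Let $t_i$ be the collar coordinate on $Y_i$. It is constant along all the factors $P_j$. Functions of $t_i$ which vanish near $3$ are extended by zero to $Y$.

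Choose a smooth function $\mu$ with $\mu(0)=2$, $\mu'<0$ on $[0,1)$ and $\mu=0$ on $[1,3)$. Then
$$M'=\Big\{\sum_i\mu(t_i)=1\Big\}$$
is a smooth closed hypersurface. The region $\{\sum_i\mu(t_i)\le1\}$ is a spin bordism over $X$ between $M$ and $M'$. Each point of $M'$ has some $t_i<1$. Moreover, $M'\cap Y_I$ is a product $V_I\times P^I$. We show that $M'$ is admissible.

Fix $\varepsilon$-metrics $h_i$ on the $P_i$ and arbitrary metrics $g_I$ on the $V_I$. Choose a cutoff function $\phi$ which is $1$ on $[0,2]$ and $0$ near $3$. The functions
$$\psi_I=\prod_{i\in I}\phi(t_i)\prod_{i\notin I}\big(1-\phi(t_i)\big),\qquad I\ne\emptyset,$$
form a partition of unity on $M'$. Put
$$g=\sum_I\psi_I\Big(g_I+\sum_{i\in I}h_i\Big).$$
Where $t_j<2$ for all $j\in J$, only the sets $I\supset J$ contribute. In that region $g=\bar g_J+\sum_{j\in J}h_j$, with $\bar g_J$ a metric on an open subset of $V_J$.

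Choose another cutoff function $f$, with values in $[0,1]$, which is $1$ on $[0,1]$ and $0$ on $[3/2,3)$. For $\lambda>1$ put
$$a_i=\lambda^{1-f(t_i)},\qquad g_\lambda=\lambda^2g+\sum_i(a_i^2-\lambda^2)h_i.$$
Given $x\in M'$, let $J=\{j:x\in Y_j,\ t_j(x)<2\}$. Near $x$ the metric $g_\lambda$ is the multiply warped product
$$g_\lambda=\lambda^2\bar g_J+\sum_{j\in J}a_j^2h_j.$$

With respect to $\lambda^2\bar g_J$, the gradient of $\log a_j$ is $O(\lambda^{-1}\log\lambda)$ and its Hessian is $O(\lambda^{-2}\log\lambda)$. The warped product formulas therefore give
$$R(g_\lambda)=\sum_{j\in J}a_j^{-2}R(h_j)+O(\lambda^{-2}\log^2\lambda)\qquad(\lambda\to\infty).$$
The error is uniform, since $M'$ is compact.

All coefficients $a_j^{-2}$ lie in $[0,1]$, and at least one equals $1$. By convexity, the sum on the right lies in a compact subset of $C_n(\varepsilon)$ which is independent of $\lambda$. Hence $g_\lambda$ is an $\varepsilon$-metric for large $\lambda$. $\square$

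## 6 Proof of Theorems 1.1 and 1.2

We use four results from bordism theory. Let $I_n(X)$ denote the kernel of $\Omega^{Spin}_n(X)\to ko_n(X)$, where $X$ is a CW complex.

**(A)** After localization at 2, the group $I_n(X)$ equals the image of $\Psi$. This is Stolz's theorem [St2]; see also [Bo, Theorem 8.1].

**(B)** The ring $\Omega_*^{Spin}[\frac12]$ is polynomial over $\mathbb Z[\frac12]$ on classes $z_i$ of degree $4i$, $i\ge1$. For $i\ge2$ the $z_i$ can be chosen in the image of $\Psi$ [KS, Proposition 4.2].

**(C)** Let $\Sigma$ consist of manifolds representing $z_2,z_3,\dots$. Then there is an isomorphism $\Omega_n^{Spin,\Sigma}(X)[\frac12]\cong ko_n(X)[\frac12]$ compatible with the maps from spin bordism. This is the Baas–Sullivan description of $ko[\frac12]$ used by Jung; see [RS], [F]. For fixed $n$, only finitely many members of $\Sigma$ matter.

**(D)** For $n>0$, the group $\Omega_n^{SO}$ is generated by total spaces of bundles with fibre $\mathbb{CP}^k$, $k\ge1$, whose structure groups act by Fubini–Study isometries.

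The generators in (D) are those used in [GL]. Modulo torsion, they are products of complex projective spaces and Milnor hypersurfaces. The torsion is generated by hypersurfaces dual to $w_1$ in products of Wall's generators [W]. Each such product is a $\mathbb{CP}^k$-bundle. The integral lift of $w_1$ is pulled back from its base, so the hypersurface can be chosen to be a $\mathbb{CP}^k$-bundle too.

**Lemma 6.1.** *For every CW complex $X$ we have $I_n(X)\subset\Omega_n^{adm}(X)$.*

*Proof.* Let $x\in I_n(X)$. By (A) and Corollary 4.3, an odd multiple of $x$ lies in $\Omega_n^{adm}(X)$.

By (B) and Corollary 4.3, the classes $z_i$ with $i\ge2$ have admissible representatives. Use these as the list $\Sigma$. By (C), some multiple $2^sx$ vanishes in $\Omega_n^{Spin,\Sigma}(X)$. By Theorem 5.1, this multiple lies in $\Omega_n^{adm}(X)$.

The two multipliers are coprime, so $x\in\Omega_n^{adm}(X)$. $\square$

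*Proof of Theorem 1.2.* Let $M_0\to B\pi$ be a closed spin manifold, possibly empty, which has a $C$-metric and the same $ko$-class as $M$. By Lemma 6.1, the class $[M]-[M_0]$ is represented by an admissible manifold $M_1$. By Lemma 2.1(ii), $M_1$ has a $C$-metric. Thus $M$ is spin bordant over $B\pi$ to $M_0\sqcup M_1$, which has a $C$-metric. Corollary 2.6(i) finishes the proof. $\square$

*Proof of Corollary 1.3.* A psc metric forces the index of $M$ in $KO_n(C_r^*\pi)$ to vanish, by Rosenberg's theorem; see [RS]. By injectivity the class in $ko_n(B\pi)$ vanishes, and Theorem 1.2 applies. The converse follows from Lemma 2.1(ii). $\square$

*Proof of Theorem 1.1.* A $C$-metric is psc by Lemma 2.1(ii). If $M$ is spin, such a metric forces $\alpha(M)=0$ [Hi]. This proves necessity.

Suppose that $M$ is spin and $\alpha(M)=0$. The map $ko_n(pt)\to KO_n(pt)$ is an isomorphism for $n\ge0$, so Theorem 1.2 gives a $C$-metric.

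Suppose finally that $M$ is not spin. By (D), Lemma 2.2 and Corollary 2.4(i), it is oriented bordant to an admissible manifold. Corollary 2.6(ii) gives a $C$-metric on $M$. $\square$

**Remark 6.2.** Hoelzel's surgery theorem also covers open invariant conditions $C$ which need not be convex, but which satisfy an inner cone condition with respect to $R_\sigma$ [Ho, Theorem B]. Such a nonempty $C$ contains $R_0+C'$ for some operator $R_0$ and some surgery cone $C'$. If $g$ is a $C'$-metric on a closed manifold, then $t^2g$ is a $C$-metric for small $t>0$. So a manifold of dimension at least five satisfies all these conditions as well, provided it is simply connected and non-spin, or spin with vanishing class in $ko_n(B\pi)$.
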